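\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{main}{Main Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\cor}{\mathbf k}
\newcommand{\CC}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\RR}{\mathbf R}
\newcommand{\rr}{\mathbf r}
\newcommand{\de}{\mathfrak d}
\newcommand{\s}{\mathsf s}
\newcommand{\hV}{\widehat V}
\newcommand{\hL}{\widehat L}
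\newcommand{\hP}{\widehat P}
\newcommand{\Rmod}{R\text{-}\mathrm{mod}_0}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}

\title[Non-symmetric quiver Hecke algebras and R-matrices]
{Non-symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum affine algebra, Quiver Hecke algebra, Schur-Weyl duality}

\begin{document}

\begin{abstract}
Let $R$ be a quiver Hecke algebra of indecomposable symmetrizable type over an algebraically closed field $\cor$. For types $A$, $D$, $E$ in characteristic zero, the duality of Kang, Kashiwara and Kim is an exact tensor functor from $R$-modules to modules over a quantum affine algebra which preserves simple modules. We determine all the pairs $(R,\cor)$ admitting such a functor: $R$ must be of finite type, and if it is not symmetric then the characteristic of $\cor$ must be the lacing number. In all these cases we construct a tensor equivalence with a category $\CC_Q$ of Hernandez-Leclerc type, under which the dual root modules become fundamental representations. Types $B$, $C$, $F_4$, $G_2$ are realized by twisted quantum affine algebras in characteristic $2$ or $3$.
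\end{abstract}

\maketitle

\section*{Introduction}

The quiver Hecke algebras of Khovanov-Lauda (\cite{KL}) and Rouquier (\cite{R08}) are defined for every symmetrizable Cartan matrix. If $R$ is the one attached to a finite-dimensional simple Lie algebra $\g_0$, then the category $\Rmod$ of its finite-dimensional nilpotent modules categorifies the coordinate ring of the corresponding unipotent group.

For simply-laced $\g_0$, Hernandez and Leclerc (\cite{HL15}) found the same ring in another place. To a Dynkin quiver $Q$ they attached a subcategory $\CC_Q$ of the category $\CC_\g$ of finite-dimensional integrable modules over the untwisted quantum affine algebra $U'_q(\g)$. Kang, Kashiwara and Kim (\cite{KKK15}) explained the coincidence by an exact tensor functor from $R$-modules to $\CC_Q$, which takes dual root modules to fundamental representations and simple modules to simple modules. Their hypothesis on poles in type $E$ was verified in \cite{Fu20,OS19}, and Fujita (\cite{Fu22,Fu20}) proved that the functor is an equivalence. The construction was carried over to all affine types in \cite{KKKO16,KO19,OS19} and to strong duality data in \cite{KKOP24}. Naoi (\cite{Na21}) proved the equivalence with $\CC_Q$ in all affine types.

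In each of these results the base field has characteristic zero and $R$ is of type $A$, $D$ or $E$, even if $\g$ is not simply-laced. Duality functors for non-symmetric $R$ were defined in \cite{KP18,KKOP24b}, but from data in another quiver Hecke category or in an abstract monoidal category. On the other hand, Kashiwara and Oh (\cite{KO23}) showed that the dual root modules of types $B$, $C$, $F_4$, $G_2$ behave much like fundamental representations (see also \cite{FHR22}). This leads one to ask for which quiver Hecke algebras the theorem of \cite{KKK15} is true.

In this paper we give the complete answer. We fix an algebraically closed field $\cor$ of characteristic $\ell\ge0$, and an element $q\in\cor$ transcendental over the prime field. All functors are $\cor$-linear.

\begin{main}
Let $R$ be the quiver Hecke algebra over $\cor$ associated with an indecomposable symmetrizable generalized Cartan matrix $A$ and an arbitrary choice of parameters. The following conditions are equivalent.
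\begin{enumerate}[{\rm(a)}]
\item For some affine Kac-Moody algebra $\g$, there is an exact tensor functor $\Rmod\to\CC_\g$ which takes simple modules to simple modules.
\item For some $\g$, the category $\Rmod$ is tensor equivalent to a full subcategory of $\CC_\g$ stable under subquotients, extensions and tensor products.
\item $A$ is of finite type, and its lacing number $r$ satisfies $r=1$ or $r=\ell$.
\end{enumerate}
Under {\rm(c)}, take $\g$ from the table
\[
\begin{array}{c|ccccc}
A & X_N\ (X=A,D,E) & B_n & C_n & F_4 & G_2\\ \hline
r & 1&2&2&2&3\\
\g & X_N^{(1)} & D_{n+1}^{(2)} & A_{2n-1}^{(2)} & E_6^{(2)} & D_4^{(3)}
\end{array}
\]
Then for every orientation $Q$ of the Dynkin diagram of $A$ there is a tensor equivalence $\F\colon\Rmod\to\CC_Q$ which takes the dual root modules to fundamental representations.
\end{main}

For $r=1$ and $\ell=0$, the last statement is Fujita's theorem. Our interest is in the case $r>1$, where the mechanism is as follows. In a twisted type, the natural parameter of a fundamental representation is the spectral parameter at a short node and its $r$-th power at a long node. In local coordinates $x$, $y$, an R-matrix between a short and a long node therefore has its pole along $(1+x)^r=1+y$. If $\ell=r$, this is the curve $x^r=y$ which defines the non-symmetric quiver Hecke algebra. In characteristic zero the $r$ points above $y=0$ are distinct, and one sees the unfolded Dynkin diagram instead; compare Webster's unfurling (\cite{We16}).

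The functor $\F$ is built as in \cite{KKK18}. The proofs of Fujita and Naoi use affine highest weight structures on the quantum affine side in characteristic zero, and we argue differently. We compute $\Hom$ and $\Ext^1$ by rigidity, starting from an exact sequence (Proposition~\ref{prop:data}) which lifts the $q$-boson relation of \cite{HL15}; a diagrammatic lift of that relation is given in \cite{Qu25}. The results that we take from characteristic zero are collected in Theorem~\ref{thm:char0}. The implication (a)$\Rightarrow$(c) has two parts. Infinite types are excluded by a growth estimate (Theorem~\ref{thm:infinite}), suggested by imaginary Schur-Weyl duality (\cite{KM17}). The wrong characteristics are excluded by comparing the deformations coming from $R$ with the spectral shift (Theorem~\ref{thm:nogo}).

In Section 1 we fix notation and treat R-matrices over $\cor$. In Section 2 we define $\CC_Q$ and reduce the denominators modulo $\ell$. In Section 3 we construct $\F$ and prove that it is an equivalence, which gives (c)$\Rightarrow$(b). Section 4 proves (a)$\Rightarrow$(c). The implication (b)$\Rightarrow$(a) is clear.

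\section{Quiver Hecke algebras and quantum affine algebras}

\subsection{Quiver Hecke algebras}\label{ss:KLR}
Let $A=(a_{ij})_{i,j\in J}$ be symmetrizable with $J$ finite, and choose an invariant form with $(\alpha_i,\alpha_i)\in2\Z_{>0}$. The parameters are polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ with $Q_{ii}=0$. For $i\ne j$, the polynomial $Q_{ij}$ is homogeneous of degree $-2(\alpha_i,\alpha_j)$ for $\deg u=(\alpha_i,\alpha_i)$ and $\deg v=(\alpha_j,\alpha_j)$, and it involves the monomial $u^{-a_{ij}}$. The algebra $R(n)$ is generated by orthogonal idempotents $e(\nu)$ $(\nu\in J^n)$ with sum $1$, by $x_1,\dots,x_n$, and by $\tau_1,\dots,\tau_{n-1}$. The $e(\nu)$ and $x_a$ all commute, $\tau_ae(\nu)=e(s_a\nu)\tau_a$, $\tau_a\tau_b=\tau_b\tau_a$ for $|a-b|>1$, and
\begin{align*}
\tau_a^2e(\nu)&=Q_{\nu_a,\nu_{a+1}}(x_a,x_{a+1})e(\nu),\\
(\tau_ax_b-x_{s_a(b)}\tau_a)e(\nu)&=\delta_{\nu_a,\nu_{a+1}}(\delta_{b,a+1}-\delta_{b,a})e(\nu),\\
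(\tau_{a+1}\tau_a\tau_{a+1}-\tau_a\tau_{a+1}\tau_a)e(\nu)&=\delta_{\nu_a,\nu_{a+2}}
\frac{Q_{\nu_a,\nu_{a+1}}(x_a,x_{a+1})-Q_{\nu_a,\nu_{a+1}}(x_{a+2},x_{a+1})}{x_a-x_{a+2}}e(\nu).
\end{align*}
It is graded by $\deg x_ae(\nu)=(\alpha_{\nu_a},\alpha_{\nu_a})$ and $\deg\tau_ae(\nu)=-(\alpha_{\nu_a},\alpha_{\nu_{a+1}})$. It is the direct sum of its weight components $R(\beta)$, and $R(n)e(\nu)$ is free of rank $n!$ over $\cor[x_1,\dots,x_n]$ with a basis $\{\tau_we(\nu)\}_{w\in\mathfrak S_n}$.

Let $\Rmod$ be the category of finite-dimensional modules over $R=\bigoplus_nR(n)$ on which the $x_a$ are nilpotent. It is a tensor category under the convolution $\circ$, and its simple objects are the simple graded modules with the grading forgotten. A \emph{word} of $M$ is a $\nu$ with $e(\nu)M\neq0$. We write $S(i)$ for the one-dimensional module of weight $\alpha_i$ and set $M(\nu)=S(\nu_1)\circ\cdots\circ S(\nu_n)$. We call a module \emph{filtered} if it has a finite filtration with quotients of the form $M(\nu)$.

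The linear dual satisfies $(M\circ N)^*\simeq N^*\circ M^*$ (\cite[Theorem 2.2]{LV11}). By inducing from the subalgebra generated by the $e(\nu)$ and $x_a$, one sees that every module is a quotient of a filtered one, and that every simple module of non-zero weight is a quotient of some $S(i)\circ S'$ with $S'$ simple. Dualizing, we obtain:
\begin{enumerate}[(R1)]
\item Every object of $\Rmod$ embeds into a filtered module. Every simple module of non-zero weight embeds into some $S'\circ S(i)$ with $S'$ simple.
\end{enumerate}
Suppose that $A$ is of finite type. Since the diagram is a tree, all choices of parameters give the same tensor category, by rescaling the generators. The following holds over any field (\cite[\S3, \S4]{McN15}).
\begin{enumerate}[(R1)]\setcounter{enumi}{1}
\item $R(n)$ has finite global dimension.
\item A convex order $\succ$ on the set $\Delta_+$ of positive roots determines simple modules $S(\beta)$ $(\beta\in\Delta_+)$, the \emph{dual root modules}. Their convolution powers are simple. Every simple module is the head of exactly one product $S(\beta_1)\circ\cdots\circ S(\beta_l)$ with $\beta_1\succeq\cdots\succeq\beta_l$.
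\end{enumerate}

\subsection{Quantum affine algebras over $\cor$}
Let $\g$ be any affine Kac-Moody algebra, with index set $I=I_0\sqcup\{0\}$ as in \cite[\S1.3]{KKK15}. We normalize the form so that the numbers $\s_i=(\alpha_i,\alpha_i)/2$ have minimum $1$, and put $q_i=q^{\s_i}$.

Let $\OO$ be the localization of $\Z[q]$ at the prime ideal $(\ell)$. It maps to $\cor$, and it contains $\Q(q)\cap\Z((q^{\pm1}))$ for either sign. In the quantum affine algebra over $\Q(q)$, the elements $e_i,f_i,K_i^{\pm1}$ $(i\in I)$ generate an $\OO$-subalgebra $U_\OO$ which contains all the divided powers. We set $U'_q(\g)=\cor\otimes_\OO U_\OO$. Its coproduct is given by
\[ \Delta(e_i)=e_i\otimes K_i^{-1}+1\otimes e_i,\qquad \Delta(f_i)=f_i\otimes1+K_i\otimes f_i,\qquad \Delta(K_i)=K_i\otimes K_i. \]
Let $\CC_\g$ be the category of finite-dimensional modules with a decomposition $M=\bigoplus M[\lambda]$ by classical weights. All the weights have level zero. The \emph{spectral shift} $M_u$ is the twist of $M$ by $e_0\mapsto ue_0$, $f_0\mapsto u^{-1}f_0$. We write $\D$ for the right dual, so that
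\begin{equation}\label{eq:adj}
\begin{aligned}
\Ext^c(M\otimes X,Y)&\simeq\Ext^c(X,\D M\otimes Y),\\
\Ext^c(X\otimes M,Y)&\simeq\Ext^c(X,Y\otimes\D^{-1}M).
\end{aligned}
\end{equation}
For $c=0,1$ we put $H^c(M)=\Ext^c_{\CC_\g}(\one,M)$, and we extend $H^c$ to unions of objects of $\CC_\g$ by direct limits. Short exact sequences give six-term exact sequences. Note that $H^1(\one)=0$ for weight reasons.

A weight vector killed by all the $e_i$ has a dominant weight of level zero. Hence its weight is $0$ and it is invariant. The same is true for the $f_i$.

\begin{lemma}\label{lem:generic}
Let $X,Y\in\CC_\g$. For all but finitely many $u\in\cor^\times$,
\begin{enumerate}[{\rm(i)}]
\item $\dim H^0(Y\otimes X_u)\le\dim H^0(Y)\cdot\dim H^0(X)$,
\item $H^1(Y\otimes X_u)=0$, provided that $H^0(X)=H^0(Y)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $N\in\CC_\g$, consider the complex
\[ N[0]\longrightarrow\bigoplus_{i}N[\alpha_i]\oplus\bigoplus_{j}N[-\alpha_j]\longrightarrow\bigoplus_{i,j}N[\alpha_i-\alpha_j] \]
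with maps $n\mapsto(e_in,f_jn)$ and $(a_i,b_j)\mapsto(e_ib_j-f_ja_i)$. Its cohomology in degree $0$ is $H^0(N)$. An extension of $\one$ by $N$ gives a cocycle, obtained by applying the generators to a lift of $1$ of weight $0$. The extension splits if this cocycle is a coboundary.

Take $N=Y\otimes X_u$ and write $u=v^{m}$, where $m$ is the height of the null root. After rescaling weight spaces, $X_u$ is the twist of $X$ by $e_i\mapsto ve_i$, $f_i\mapsto v^{-1}f_i$ for all $i\in I$. Then $v^{-1}e_i$ and $f_j$ act on $N$ by
\[ 1\otimes e_i+v^{-1}e_i\otimes K_i^{-1}\quad\text{and}\quad f_j\otimes1+v^{-1}K_j\otimes f_j. \]
Thus the rescaled complex depends polynomially on $v^{-1}$. At $v^{-1}=0$ it is a weight component of the tensor product of the two-term complexes $(f_j)\colon Y\to Y^I$ and $(e_i)\colon X\to X^I$. Their kernels are $H^0(Y)$ and $H^0(X)$. Both assertions follow from the K\"unneth formula and semicontinuity.
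\end{proof}

\subsection{R-matrices}\label{ss:R}
The canonical basis is almost orthonormal (\cite[14.2.3]{Lus93}), so the inverse of its Gram matrix has entries in $\OO$. Hence the quasi-R-matrix of \cite[4.1.2]{Lus93} is defined over $\OO$. We thus have over $\cor$ the universal R-matrix
\[ \cor((u))\otimes(M\otimes N_u)\xrightarrow{\ \sim\ }\cor((u))\otimes(N_u\otimes M). \]
It is natural in $M$ and $N$, and compatible with tensor products in each variable.

Let $M$ and $N$ be simple. By \eqref{eq:adj},
\[\End(M\otimes N_u)\simeq H^0\bigl(\D M\otimes M\otimes(N\otimes\D^{-1}N)_u\bigr).\]
For generic $u$ this space is one-dimensional by Lemma~\ref{lem:generic}. It follows that the intertwiners $M\otimes N_u\to N_u\otimes M$ over $\cor(u)$ form a line, and that the non-zero ones are proportional to the universal R-matrix. Choose one which is regular and non-zero at $u=1$. Its value there is denoted by $\rr_{M,N}\colon M\otimes N\to N\otimes M$.

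A simple module $L$ is \emph{real} if $L\otimes L$ is simple. The next lemma is due to Kang, Kashiwara, Kim and Oh (\cite{KKKO15,KKKO18}). We include a proof because we need it over $\cor$.

\begin{lemma}\label{lem:KKKO}
Let $M,N$ be simple modules, one of which is real. Then $N\otimes M$ has a simple socle, equal to $\Img\rr_{M,N}$, and $\Hom(M\otimes N,N\otimes M)=\cor\,\rr_{M,N}$.
\end{lemma}
\begin{proof}
We assume that $M$ is real; the other case is the mirror image. First we note:
\begin{itemize}
\item[$(*)$] if $0\neq Y\subset N\otimes M$ and $X\subset M\otimes N$ are submodules such that $M\otimes Y\subset X\otimes M$, then $X=M\otimes N$.
\end{itemize}
Indeed, the contraction $Y\otimes\D M\to N$ is non-zero and hence onto. Contracting the last factor in $M\otimes Y\subset X\otimes M$ gives $(*)$.

Put $\rr=\rr_{M,N}$. Since $\rr_{M,M}$ is a non-zero scalar, naturality of the universal R-matrix gives
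\[ (\rr\otimes M)(M\otimes Y)\subset Y\otimes M,\qquad (\rr\otimes M)(M\otimes f)=(f\otimes M)(M\otimes\rr) \]
for all submodules $Y\subset N\otimes M$ and all $f\colon M\otimes N\to N\otimes M$. By $(*)$ with $X=\rr^{-1}(Y)$, every $Y\ne0$ contains $S=\Img\rr$. So $S$ is the simple socle. The second identity gives $M\otimes S\subset f^{-1}(S)\otimes M$ and $M\otimes f(\Ker\rr)\subset\Ker\rr\otimes M$. By $(*)$ we get $\Img f\subset S$ and $f(\Ker\rr)=0$, whence $f\in\cor\,\rr$.
\end{proof}

\section{The category $\CC_Q$}

In Sections 2 and 3, $\g_0$ is a finite-dimensional simple Lie algebra with lacing number $r$, and $\g$ is the affine algebra $X_N^{(r)}$ given by the table in the introduction. Thus $I_0$ indexes the simple roots of $\g_0$. We assume that
\begin{equation}\label{eq:hyp}
r=1\quad\text{or}\quad r=\ell.
\end{equation}

\subsection{The Auslander-Reiten quiver}\label{ss:AR}
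Let $\mathsf g$ be the simple Lie algebra of type $X_N$, with index set $\mathsf I$. Then $\g_0$ is the fixed subalgebra of a diagram automorphism $\sigma$ of order $r$. We regard $i\in I_0$ as a $\sigma$-orbit in $\mathsf I$. It has $r/\s_i$ elements, no two of which are adjacent. The two algebras have the same Coxeter number $h$. As usual, $*$ denotes the diagram involution given by the longest element.

Let $Q$ be an orientation of the Dynkin diagram of $\g_0$ with a height function $\xi\colon I_0\to\Z$, so that $\xi_j=\xi_i-1$ for each arrow $i\to j$. It lifts to a $\sigma$-invariant quiver $\mathsf Q$ on $\mathsf I$. Set
\[ \widehat I_0=\{(i,p)\,;\,p-\xi_i\in2\Z\},\qquad \widehat{\mathsf I}=\{(\imath,p)\,;\,\imath\in i,\ (i,p)\in\widehat I_0\}. \]
The Auslander-Reiten quiver of $\mathsf Q$ places the positive roots of $\mathsf g$ at distinct points of $\widehat{\mathsf I}$ (\cite[\S3.1, \S3.2]{KKK15}), and it does so $\sigma$-equivariantly. The map $\alpha_\imath\mapsto\alpha_i$ $(\imath\in i)$ identifies the $\sigma$-orbits of positive roots of $\mathsf g$ with $\Delta_+$. We obtain an injection
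\[ \Delta_+\ni\beta\longmapsto(i_\beta,p_\beta)\in\widehat I_0,\qquad\text{with }\ \s_{i_\beta}=(\beta,\beta)/2. \]
A triple $\beta,\gamma,\beta+\gamma$ in $\Delta_+$ lifts to a triple of the same kind for $\mathsf g$. Every ordering of the Auslander-Reiten quiver by decreasing $p$ comes from an adapted reduced expression and is therefore convex. Hence $p_{\beta+\gamma}$ lies strictly between $p_\beta$ and $p_\gamma$. We fix a total order on $\Delta_+$ such that $p_\beta>p_\gamma$ implies $\beta\succ\gamma$. It is convex, and we use it in (R3).

\subsection{Fundamental representations}
For $i\in I_0$, let $\VV_i$ be the extremal weight module of level zero fundamental weight $\varpi_i$ (\cite[\S5]{Kas02}). It has an automorphism $z_i$ of weight $\s_i\delta$, where $\delta$ is the null root. Its global basis spans a $U_\OO$-stable lattice, free of finite rank over $\OO[z_i^{\pm1}]$, so that $\VV_i$ makes sense over $\cor$. The fiber at $z_i=1$ is the fundamental representation $V(\varpi_i)$, and the fiber at $z_i=a^{\s_i}$ is $V(\varpi_i)_a$.

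Over $\Q(q)$, the module $V(\varpi_i)$ has a global basis and a simple crystal. Recall that a simple crystal is connected, that its extremal elements have their weights in a single Weyl group orbit, and that these weights have multiplicity one. Tensor products of simple crystals are simple (\cite[\S1]{AK97}).

\begin{lemma}\label{lem:fund}
The following hold over $\cor$.
\begin{enumerate}[{\rm(i)}]
\item Every product $V(\varpi_{i_1})\otimes\cdots\otimes V(\varpi_{i_n})$ is simple.
\item The $\cor[z_i^{\pm1}]$-linear right dual of $\VV_i$ is the spectral shift of $\VV_{i^*}$ by $(-q)^h$.
\item $H^0(V(\varpi_i))=H^1(V(\varpi_i))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Use the tensor product of the global bases. On each weight space the Kashiwara operators are polynomials in $e_j,f_j$ with coefficients in $\Z[q^{\pm1},(q^m-1)^{-1};m\geq 1]$. So their matrix entries lie in $\Z((q))$. The entries are also regular at $q=0$, and hence they lie in $\Z[[q]]$. Therefore the crystal basis $B$ remains a crystal basis over $\mathbb F(q)$, where $\mathbb F$ is the prime field of $\cor$.

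A non-zero submodule yields a non-zero graded subspace of $\mathbb FB$ stable under the Kashiwara operators. Take a vector in it whose weight has maximal norm. Every element of $B$ in its support is extremal. Hence the subspace contains an element of $B$, and then all of $B$. The module is thus simple over $\mathbb F(q)$. It is absolutely simple since it has a one-dimensional weight space.

(ii) In characteristic zero the fibers are isomorphic, the shift being $\pm q^h$; the sign agrees with that of $(-q)^h$ except possibly when $r=2$ (\cite[Appendix A]{AK97}, \cite{KKOP22}). Scale a generic isomorphism so that it is primitive over the factorial ring $\OO[z_i^{\pm1}]$. Modulo any prime of height one it is a non-zero map of simple modules. So its determinant is a unit, and we may specialize to $\cor$.

(iii) Put $V=V(\varpi_i)$. Clearly $H^0(V)=0$. In type $A_1^{(1)}$ the middle term of the complex in Lemma~\ref{lem:generic} is zero, so assume $|I|\ge3$. The image of $e_j$ in a fundamental representation is spanned by part of the global basis (\cite[\S5]{Kas93}, \cite[\S6]{Kas02}). This persists over $\cor$, because the rank of $e_j$ is determined by the character. By (ii), $V$ therefore has a basis of weight vectors in which every $\Ker e_j$ is a coordinate subspace.

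Let $0\to V\to E\to\one\to0$ be exact. Let $\mathcal A_j$ be the set of lifts of $1$ in $E[0]$ which are killed by $e_j$. Any two vertices $j,j'$ span a subdiagram of finite type, and the sequence splits over the corresponding subalgebra. Indeed, the quantum Casimir operator of that subalgebra (\cite[6.1]{Lus93}) is defined over $\OO$, and its eigenvalue $q^{\pm(\lambda,\lambda+2\rho)}$ differs from $1$ for a dominant $\lambda\ne0$. Hence $\mathcal A_j\cap\mathcal A_{j'}\neq\emptyset$. Each $\mathcal A_j$ is defined by prescribing the values of some coordinates, so $\bigcap_j\mathcal A_j\neq\emptyset$. A vector in this intersection is invariant.
\end{proof}

For $(i,p)\in\widehat I_0$ we write $V(i,p)=V(\varpi_i)_{(-q)^p}$. Then $\D V(i,p)\simeq V(i^*,p+h)$.

\begin{definition}
Put $V_\beta=V(i_\beta,p_\beta)$ for $\beta\in\Delta_+$. We define $\CC_Q$ as the smallest full subcategory of $\CC_\g$ which contains $\one$ and the $V_\beta$ and is stable under subquotients, extensions and tensor products.
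\end{definition}

For $r=1$ and $\ell=0$, this is the category of \cite{HL15} up to a spectral shift.

\begin{lemma}\label{lem:vanish}
Let $V=V(i,p)$, $Y\in\CC_\g$ and $c\in\{0,1\}$.
\begin{enumerate}[{\rm(i)}]
\item If $\D^{2m}V\otimes Y\simeq Y\otimes\D^{2m}V$ for all $m\ge1$, then $H^c(Y\otimes V)=0$.
\item If $\D^{-2m}V\otimes Y\simeq Y\otimes\D^{-2m}V$ for all $m\ge1$, then $H^c(V\otimes Y)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:adj} and the hypothesis of (i),
\[ H^c(Y\otimes V)\simeq\Ext^c(\D V,Y)\simeq H^c(\D^2V\otimes Y)\simeq H^c(Y\otimes\D^2V). \]
By iteration, $H^c(Y\otimes V)\simeq H^c(Y\otimes V_u)$ for $u=q^{2hm}$ and all $m\geq0$. But $H^c(Y\otimes V_u)=0$ for all but finitely many $u$. To see this, apply Lemma~\ref{lem:generic} to the non-trivial composition factors of $Y$ and Lemma~\ref{lem:fund}~(iii) to the trivial ones. The proof of (ii) is symmetric.
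\end{proof}

\subsection{Denominators and their reduction}
For $i,j\in I_0$, put $m=\max(\s_i,\s_j)$ and $w=z_j^{m/\s_j}/z_i^{m/\s_i}$. Over $\Q(q)$, let $R^{\rm norm}_{i,j}$ be the rational intertwiner $\VV_i\otimes\VV_j\to\VV_j\otimes\VV_i$ which exchanges the dominant extremal vectors. By homogeneity its monic denominator is a polynomial $d_{i,j}(w)$. Set
\[ \RR_{i,j}=d_{i,j}(w)R^{\rm norm}_{i,j},\qquad D_{i,j}(w)=d_{i,j}(w)d_{j,i}(w^{-1}). \]
Then $\RR_{j,i}\RR_{i,j}=D_{i,j}$. For fibers $V$ of $\VV_i$ and $V'$ of $\VV_j$, let $\de(V,V')=\de(V',V)$ be the order of the zero of $D_{i,j}$, as a function of $w$, at the corresponding point. In characteristic zero this is the invariant $\de$ of \cite{KKOP20}.

\begin{theorem}[\cite{KKK15,KKKO16,OS19,KKOP22,KKOP24}]\label{thm:char0}
Work over an algebraic closure of $\Q(q)$. There are roots of unity $\epsilon_\imath$ $(\imath\in\mathsf I)$, whose orders are powers of $r$, such that the modules
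\[ \mathsf V(\imath,p)=V(\varpi_i)_{\epsilon_\imath(-q)^p}\qquad\bigl((\imath,p)\in\widehat{\mathsf I},\ \imath\in i\bigr) \]
are pairwise non-isomorphic and have the following properties.
\begin{enumerate}[{\rm(a)}]
\item $\D\mathsf V(\imath,p)\simeq\mathsf V(\imath^*,p+h)$. If $V'$ is fundamental and $\de(\mathsf V(\imath,p),V')>0$, then $V'\simeq\mathsf V(\jmath,p')$ for some $(\jmath,p')\in\widehat{\mathsf I}$ with $|p-p'|\le h$.
\item Let $\mathsf L_\imath$ be the module at the position of the simple root $\alpha_\imath$ of $\mathsf g$. Then $\de(\D^k\mathsf L_\imath,\mathsf L_\jmath)$ equals $1$ if $k=0$ and $\imath,\jmath$ are adjacent, or if $k=\pm1$ and $\imath=\jmath$. It equals $0$ otherwise.
\item The module at the position of a positive root $\alpha_{\imath_1}+\cdots+\alpha_{\imath_n}$ is a composition factor of $\mathsf L_{\imath_1}\otimes\cdots\otimes\mathsf L_{\imath_n}$, for some ordering of the summands.
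\end{enumerate}
\end{theorem}

Here (a) is read off from the denominator formulas, which are collected in \cite[Appendix A]{KKOP22}. Property (b) says that $\{\mathsf L_\imath\}$ is a strong duality datum (\cite[\S6]{KKOP24}). Property (c) holds because the duality functor of type $X_N$ is exact and takes dual root modules to these fundamental representations.

By \eqref{eq:hyp}, the map $\OO\to\cor$ extends to $\OO[\epsilon_\imath\,;\imath\in\mathsf I]$ with $\epsilon_\imath\mapsto1$. Thus all the $\mathsf V(\imath,p)$ with $\imath\in i$ reduce to the same module $V(i,p)$.

\begin{lemma}\label{lem:reduce}
The polynomial $d_{i,j}$ and the map $\RR_{i,j}$ are defined over $\OO$. Over $\cor$, we have
\begin{equation}\label{eq:sum}
\de\bigl(V(i,p),V(j,p')\bigr)=\sum_{\jmath\in j}\de\bigl(\mathsf V(\imath,p),\mathsf V(\jmath,p')\bigr)\qquad(\imath\in i,\ \s_i\le\s_j).
\end{equation}
Moreover, $\RR_{i,j}$ is invertible at a point if and only if $D_{i,j}$ does not vanish there.
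\end{lemma}
\begin{proof}
By (a), the zeros of $D_{i,j}$ are products of roots of unity and powers of $q$. Hence $d_{i,j}\in\OO[w]$. Suppose that $\ell>0$ and $\RR_{i,j}$ is not integral. Then the first integral multiple $\ell^k\RR_{i,j}$ reduces to a non-zero intertwiner which kills the product of the extremal vectors. This is impossible, because $\VV_i\otimes\VV_j$ is generically simple by Lemma~\ref{lem:fund}~(i).

To prove \eqref{eq:sum}, fix $z_i$ at the value giving $\mathsf V(\imath,p)$. Then $w$ is a constant multiple of $z_j$. By (a), each zero of $D_{i,j}$ corresponds to a module $\mathsf V(\jmath,p'')$ with $\jmath\in j$. Such a zero reduces to the point $V(j,p')$ exactly when $p''=p'$.

In characteristic zero, $\RR_{i,j}$ and $\RR_{j,i}$ vanish nowhere by Lemma~\ref{lem:KKKO}, and at a zero of $D_{i,j}$ their product is zero. So both are singular there. Thus $\det\RR_{i,j}$, which divides a power of $D_{i,j}$ in $\OO[w^{\pm1}]$, has the same zeros as $D_{i,j}$. The same is then true of their reductions.
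\end{proof}

For $t\in I_0$, put $L_t=V_{\alpha_t}$ and $(i_t,p_t)=(i_{\alpha_t},p_{\alpha_t})$. Let $\hL_t(x)$ be the base change of $\VV_{i_t}$ to $\cor[[x]]$ along $z_{i_t}\mapsto(-q)^{\s_tp_t}(1+x)$. Let $\rho_{s,t}(x,y)$ be the rational intertwiner $\hL_s(x)\otimes\hL_t(y)\to\hL_t(y)\otimes\hL_s(x)$ given by $\RR_{i_s,i_t}/d_{i_s,i_t}$. We also set
\[ E_t=\varinjlim_N\D\bigl(\hL_t/x^N\hL_t\bigr)\simeq\D\hL_t\otimes_{\cor[[x]]}\bigl(\cor((x))/\cor[[x]]\bigr), \]
where $\D\hL_t$ is the $\cor[[x]]$-linear dual. From now on $(a_{st})$ is the Cartan matrix of $\g_0$.

\begin{prop}\label{prop:data}
\begin{enumerate}[{\rm(i)}]
\item There are polynomials $P_{s,t}(x,y)$, with $P_{t,t}=1$, such that $P_{s,t}\rho_{s,t}$ is regular and such that for $s\ne t$
\[ Q_{st}(x,y):=P_{s,t}(x,y)P_{t,s}(y,x)=\begin{cases}1&\text{if }a_{st}=0,\\ \pm(x^{-a_{st}}-y^{-a_{ts}})&\text{if }a_{st}<0.\end{cases} \]
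If $a_{st}<0$, then $P_{s,t}\rho_{s,t}$ is not divisible by $Q_{st}$. Moreover $\rho_{t,t}(x,x)=\mathrm{id}$.
\item $\D^kL_s\otimes L_t\simeq L_t\otimes\D^kL_s$ for $|k|\ge2$.
\item There is an exact sequence
\[ 0\to\one^{\oplus\delta_{s,t}}\to E_s\otimes L_t\to L_t\otimes E_s\to0. \]
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\s_s\le\s_t$. A vertex $\imath\in s$ has exactly one neighbor in the orbit $t$ if $a_{st}<0$, and none otherwise. By \eqref{eq:sum} and (b), $\de(\D^kL_s,L_t)$ equals $1$ if $k=0$ and $a_{st}<0$, or if $k=\pm1$ and $s=t$. It equals $0$ in all other cases. The same follows for $\s_s>\s_t$ by symmetry. This gives (ii).

(i) Put $m=\max(\s_s,\s_t)$, and let $w_0$ be the value of $w$ at $x=y=0$. Up to a unit, $w-w_0$ is
\[ (1+x)^{m/\s_s}-(1+y)^{m/\s_t}=x^{m/\s_s}-y^{m/\s_t}, \]
where the equality holds by \eqref{eq:hyp}. Let $P_{s,t}$ be this polynomial raised to the order of the zero of $d_{i_s,i_t}$ at $w_0$. Since $m/\s_s=-a_{st}$ for adjacent vertices, we get the formula for $Q_{st}$. If $a_{st}<0$, the maps $P_{s,t}\rho_{s,t}$ and $P_{t,s}\rho_{t,s}$ have product $Q_{st}$, and neither is invertible by Lemma~\ref{lem:reduce}. So neither is divisible by $Q_{st}$. Finally, $\rho_{t,t}(x,x)$ is an endomorphism of a generically simple module, and it fixes the extremal vector.

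(iii) By Lemma~\ref{lem:fund}~(ii), the R-matrix gives a map $\RR\colon\D\hL_s\otimes L_t\to L_t\otimes\D\hL_s$ of free $\cor[[x]]$-modules. It is invertible if $s\ne t$. Let $s=t$ and $\imath\in t$. In characteristic zero, $\D\mathsf L_\imath\otimes\mathsf L_\imath$ has length two because $\de=1$ (\cite[\S4]{KKOP20}), and its socle is $\one$. So the kernel of the R-matrix at this point is $\one$. Since $D$ has a simple zero there, the determinant of the R-matrix has a simple zero too. By (b) it does not vanish at $(\D\mathsf L_\jmath,\mathsf L_\imath)$ for $\jmath\ne\imath$. Hence the reduced determinant has a simple zero at $x=0$. The cokernel of $\RR$ is then one-dimensional, so it is $\one$. Now tensor with $\cor((x))/\cor[[x]]$ and use the snake lemma.
\end{proof}

\section{The functor $\F$}

Let $R$ be the quiver Hecke algebra of type $\g_0$ with the parameters $Q_{st}$ of Proposition~\ref{prop:data}.

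\subsection{Construction and exactness}
We follow \cite{KKK18}. Put $\hP=\cor[[x_1,\dots,x_n]]$. For $\nu\in I_0^n$, let $\hV_\nu$ be the completed tensor product $\hL_{\nu_1}(x_1)\otimes\cdots\otimes\hL_{\nu_n}(x_n)$. It is free of finite rank over $\hP$. Set $\hV=\bigoplus_\nu\hV_\nu$.

Let $\omega_a$ act on $\hV\otimes_{\hP}\operatorname{Frac}\hP$ by $\rho$ on the factors $a,a+1$, followed by the exchange of the variables $x_a,x_{a+1}$. The normalized R-matrices are unitary and satisfy the Yang-Baxter equation, so the $\omega_a$ define a semilinear action of $\mathfrak S_n$. The usual formulas
\[ \tau_ae(\nu)=\begin{cases}(x_a-x_{a+1})^{-1}(\omega_a-1)e(\nu)&\text{if }\nu_a=\nu_{a+1},\\ \omega_aP_{\nu_a,\nu_{a+1}}(x_a,x_{a+1})e(\nu)&\text{if }\nu_a\ne\nu_{a+1}\end{cases} \]
then satisfy the relations of $R(n)$ (\cite[\S3.2]{R08}). These operators preserve $\hV$ by Proposition~\ref{prop:data}~(i), and they commute with $U'_q(\g)$. We make $\hV$ a right module through the anti-involution fixing the generators, and we define
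\[ \F(M)=\hV\otimes_{R(n)}M\qquad\text{for an $R(n)$-module }M\in\Rmod. \]
Associativity of the tensor product gives $\F(M\circ N)\simeq\F(M)\otimes\F(N)$, so $\F$ is a tensor functor to $\CC_\g$. In particular $\F(M(\mu))=L_\mu:=L_{\mu_1}\otimes\cdots\otimes L_{\mu_n}$.

\begin{lemma}
The functor $\F$ is exact.
\end{lemma}
\begin{proof}
Both $R(n)$ and $\hV$ are flat over the polynomial ring. Hence $\Tor_c^{R}(\hV,M)=0$ for $c>0$ if $M=M(\nu)$, and so also if $M$ is filtered. For general $M$, (R1) gives $\Tor_c^R(\hV,M)\simeq\Tor_{c+1}^R(\hV,M')$ for some $M'\in\Rmod$. We conclude by iterating and using (R2).
\end{proof}

\subsection{Homomorphisms and extensions}
For $Y\in\CC_\g$ and $c=0,1$, set
\begin{align*}
\G^c_\nu(Y)&=\varinjlim_N\Ext^c\bigl(\hV_\nu/(x_1^N,\dots,x_n^N)\hV_\nu,\,Y\bigr)\\
&\simeq H^c(E_{\nu_n}\otimes\cdots\otimes E_{\nu_1}\otimes Y).
\end{align*}
Let $\G^c=\bigoplus_\nu\G^c_\nu$, the sum being over words of all lengths. The space $\G(Y):=\G^0(Y)$ of continuous homomorphisms is a left $R$-module, and $\Hom(\F(M),Y)\simeq\Hom_R(M,\G(Y))$. We write $\eta_M\colon M\to\G\F(M)$ for the unit.

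\begin{prop}\label{prop:wick}
For $\mu\in I_0^n$, we have $\G^1(L_\mu)=0$ and $\dim\G(L_\mu)=n!$.
\end{prop}
\begin{proof}
In $E_{\nu_m}\otimes\cdots\otimes E_{\nu_1}\otimes L_{\mu_1}\otimes\cdots\otimes L_{\mu_n}$, move each $E_s$ to the right by Proposition~\ref{prop:data}~(iii). We obtain a finite filtration in which every quotient is a product of some $L_t$'s followed by some $E_s$'s. The empty product $\one$ occurs once for each bijection between the letters of $\nu$ and of $\mu$ which matches equal letters. Summed over all $\nu$, this number is $n!$. It therefore suffices to show that $H^0$ and $H^1$ vanish on each non-empty product.

The module $E_s$ has an increasing filtration with quotients $\D L_s$, so we may replace $E_s$ by $\D L_s$. Suppose that the product has the form $L_t\otimes Y$. For $k\ge1$, the module $\D^{-2k}L_t$ commutes with all the $L_s$ and $\D L_s$ by Proposition~\ref{prop:data}~(ii), so Lemma~\ref{lem:vanish}~(ii) applies. Otherwise the product is $Y\otimes\D L_t$, where $Y$ is a product of $\D L_s$'s. Then $\D^{2k+1}L_t$ commutes with $Y$ for $k\geq1$, and Lemma~\ref{lem:vanish}~(i) applies.
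\end{proof}

\begin{prop}\label{prop:unit}
The map $\eta_{M(\mu)}$ is an isomorphism for every $\mu\in I_0^n$.
\end{prop}
\begin{proof}
Assume $n\ge1$, and let $\mathfrak n$ be the maximal ideal of $\hP$. By Proposition~\ref{prop:wick}, the functor $X\mapsto\G(\hV_\mu\otimes_{\hP}X)$ on $\hP$-modules of finite length is exact and multiplies lengths by $n!$. Hence $\mathcal E=\varprojlim_N\G(\hV_\mu/\mathfrak n^N\hV_\mu)$ is a free $\hP$-module of rank $n!$, and $\mathcal E/\mathfrak n\mathcal E=\G(L_\mu)$. The right action of $R$ gives a map of free $\hP$-modules of the same rank
\[ \iota\colon R(n)e(\mu)\otimes_{\cor[x_1,\dots,x_n]}\hP\longrightarrow\mathcal E, \]
which reduces to $\eta_{M(\mu)}$. We must show that $\det\iota$ is a unit.

Suppose that a prime element $f$ divides $\det\iota$. Let $\kappa$ be the fraction field of $\hP/(f)$, and let $\bar x_a\in\kappa$ be the image of $x_a$. Put $M=R(n)e(\mu)\otimes_{\cor[x_1,\dots,x_n]}\kappa$. The kernel $M_0$ of the natural map $M\to\Hom(\hV,\hV_\mu\otimes_{\hP}\kappa)$ is then a non-zero $\kappa\otimes R$-submodule. It is proper, because it does not contain $e(\mu)$.

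By a weight of $M$ we mean a word together with generalized eigenvalues of the $x_a$. Counted with multiplicity, the weights of $M$ are the $n!$ permutations of the sequence $(\mu_a,\bar x_a)_a$. Consider the intertwiners
\[ \varphi_ae(\nu)=\begin{cases}((x_a-x_{a+1})\tau_a+1)e(\nu)&\text{if }\nu_a=\nu_{a+1},\\ \tau_ae(\nu)&\text{if }\nu_a\neq\nu_{a+1}.\end{cases} \]
They permute the weights, and their squares are $1$ and $Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})$, respectively. For $a<b$, put $g_{ab}=x_a-x_b$ if $\mu_a=\mu_b$, and $g_{ab}=Q_{\mu_a\mu_b}(x_a,x_b)$ otherwise. The $g_{ab}$ are units or pairwise non-associate primes of $\hP$. So $f$ divides at most one of them.

\emph{Case} 1: $f$ divides no $g_{ab}$ with $\mu_a\ne\mu_b$. The intertwiners are invertible on $M$, so all the weights occur in $M_0$ with the same positive multiplicity. Their multiplicity in $M$ is $1$, unless $f$ divides some $x_a-x_b$ with $\mu_a=\mu_b$, in which case it is $2$. In the latter case, take a weight in which the two equal entries are at adjacent positions $c,c+1$. Its weight space in $M_0$ is stable under $\tau_c$. The relation $\tau_cx_{c+1}-x_c\tau_c=1$ shows that it is not one-dimensional. Hence $M_0=M$, a contradiction.

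\emph{Case} 2: $f$ divides some $g_{ab}$ with $\mu_a\neq\mu_b$. The weight spaces of $M$ are now one-dimensional. For $w\in\mathfrak S_n$, let $\varphi_w$ be the product of intertwiners along a reduced expression. Then $\varphi_we(\mu)$ acts as a composition of R-matrices $\hV_{w\mu}\to\hV_\mu$, in which each pair of factors is crossed at most once. After localization at $(f)$, all these maps but at most one are invertible. The remaining one is not divisible by $f$, by Proposition~\ref{prop:data}~(i). So $\varphi_we(\mu)\notin M_0$. These vectors span the $n!$ weight spaces, and hence $M_0=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:ff}
The functor $\F$ is fully faithful, and its essential image is stable under extensions.
\end{corollary}
\begin{proof}
For filtered $M$, the two propositions show that $\eta_M$ is an isomorphism and $\G^1\F(M)=0$. For any $M$, (R1) gives an exact sequence $0\to M\to M^0\to M^1$ with $M^0$ and $M^1$ filtered. Since $\G\F$ is left exact, $\eta_M$ is an isomorphism. Thus $\F$ is fully faithful. It follows that $\G\F(M^0)\to\G\F(M^0/M)$ is onto, and so $\G^1\F(M)=0$.

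If $0\to\F(M)\to Y\to\F(N)\to0$ is exact, then so is $0\to M\to\G(Y)\to N\to0$. By the five lemma, the counit $\F\G(Y)\to Y$ is an isomorphism.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:equiv}
Assume \eqref{eq:hyp}. Then $\F$ is an equivalence of tensor categories from $\Rmod$ to $\CC_Q$, and $\F(S(\beta))\simeq V_\beta$ for every $\beta\in\Delta_+$.
\end{theorem}
\begin{proof}
We first show by induction on the height that $\F(S)$ is simple for every simple $S$. By (R1), we have $S\subset S'\circ S(t)$ with $S'$ simple. The module $N=\F(S')$ is simple by induction, and $L_t$ is real by Lemma~\ref{lem:fund}~(i). By Corollary~\ref{cor:ff}, $\rr_{L_t,N}=\F(f)$ for some $f\colon S(t)\circ S'\to S'\circ S(t)$. By Lemma~\ref{lem:KKKO}, $\F(\Img f)$ is the simple socle of $N\otimes L_t$, and so it lies in $\F(S)\ne0$. As $\F$ is exact and faithful, $\Img f\subset S$. Hence $\Img f=S$, and $\F(S)$ is simple.

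Together with Corollary~\ref{cor:ff}, this shows that the essential image of $\F$ is stable under subquotients, extensions and tensor products. It is generated by the $L_t$, so it is contained in $\CC_Q$. Reduce Theorem~\ref{thm:char0}~(c) to $\cor$. The composition factors of a reduction do not depend on the lattice, and $V_\beta$ is simple. So $V_\beta$ is a composition factor of $\F(M(\mu))$ for some word $\mu$ of weight $\beta$. Hence $V_\beta\simeq\F(S)$ for a simple $S$ of weight $\beta$, and the essential image is $\CC_Q$.

It remains to prove that $S\simeq S(\beta)$, which we do by induction on the height of $\beta$. If this fails, (R3) and the induction hypothesis give a surjection
\[ V_1\otimes\cdots\otimes V_l\twoheadrightarrow V_\beta,\qquad V_a=V(j_a,n_a),\quad n_1\ge\cdots\ge n_l,\quad l\ge2. \]
By Theorem~\ref{thm:char0}~(a) and Lemma~\ref{lem:reduce}, the modules $V(i,p)$ and $V(j,p')$ commute whenever $|p-p'|>h$. Suppose that $n_1>p_\beta$, and put $X=V_2\otimes\cdots\otimes V_l$. Then $\D V_1$ commutes with $V_\beta$, and
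\[ \Hom(V_1\otimes X,V_\beta)\simeq H^0(\D X\otimes\D V_1\otimes V_\beta)\simeq H^0(\D X\otimes V_\beta\otimes\D V_1). \]
This space is zero by Lemma~\ref{lem:vanish}~(i), which is absurd. In the same way, Lemma~\ref{lem:vanish}~(ii) excludes $n_l<p_\beta$. So all the $n_a$ equal $p_\beta$. Then $V_1\otimes\cdots\otimes V_l$ is simple by Lemma~\ref{lem:fund}~(i). Its dominant extremal weight is a sum of $l\geq2$ fundamental weights, so it is not $V_\beta$. This contradiction completes the proof.
\end{proof}

Let $U^-_{\Z[v^{\pm1}]}(\g_0)^\vee$ be the dual integral form of the negative half of the quantum group. It is the Grothendieck ring of graded $R$-modules (\cite{KL,R08}), and the $S(\beta)$ give its dual root vectors (\cite{McN15}). We therefore obtain the isomorphism of Hernandez and Leclerc for all finite types.

\begin{corollary}
Assume \eqref{eq:hyp}. The Grothendieck ring of $\CC_Q$ is isomorphic to the specialization of $U^-_{\Z[v^{\pm1}]}(\g_0)^\vee$ at $v=1$. The dual PBW basis corresponds to the products $V_{\beta_1}\otimes\cdots\otimes V_{\beta_l}$ with $\beta_1\succeq\cdots\succeq\beta_l$. These products have simple heads, and each simple object of $\CC_Q$ is the head of exactly one of them.
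\end{corollary}

\section{Non-existence of duality functors}

In this section $\g$ is an arbitrary affine Kac-Moody algebra and \eqref{eq:hyp} is not assumed. An exact functor which takes simple modules to simple modules is faithful and preserves lengths.

\subsection{Infinite types}

\begin{theorem}\label{thm:infinite}
Suppose that $A$ is indecomposable and not of finite type. Then there is no exact faithful tensor functor from $\Rmod$ to finite-dimensional vector spaces, and hence none to $\CC_\g$.
\end{theorem}
\begin{proof}
Such a functor $F$ bounds the length of $S^{\circ n}$ by $(\dim F(S))^n$. We shall find $S$ for which the length grows faster than any exponential.

Let $\beta$ be a positive imaginary root of minimal height. Then $(\beta,\beta)\le0$, and there is no smaller root on the ray of $\beta$. Choose a real linear form $\theta$ on the root lattice whose kernel consists of the rational multiples of $\beta$. A simple module of weight $\gamma\in\Ker\theta$ is called semicuspidal if $\theta\le0$ on every initial segment of each of its words. By \cite[\S2]{TW16}, such a module exists if and only if $\gamma$ is a sum of positive roots in $\Ker\theta$. Let $S$ be a semicuspidal simple module of weight $\beta$. Then $\theta<0$ on every proper non-empty initial segment of a word of $S$. Otherwise, restriction would give a semicuspidal module of smaller non-zero weight.

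Let $e\in R(n\beta)$ be the sum of the idempotents $e(\nu)$ for which $\nu$ is a concatenation of $n$ words of weight $\beta$. Suppose that a shuffle of $n$ words of $S$ is such a concatenation. Its first block is made of initial segments whose values of $\theta$ add up to $0$, so it is one of the $n$ words. By induction the shuffle is a permutation of the blocks. Hence $\dim eS^{\circ n}=n!(\dim S)^n$, and every word of $eS^{\circ n}$ is a concatenation of words of $S$.

Let $T$ be a graded composition factor of $S^{\circ n}$ with $eT\ne0$. Then $eR(n\beta)e$ maps onto $\End_\cor(eT)$. It is spanned by the elements $e\tau_wa$, where $w$ is a shuffle and $a\in R(\beta)^{\otimes n}$. By the preceding paragraph, $e\tau_w$ kills $eT$ unless $w$ is one of the $n!$ block permutations. In that case the degree of $\tau_we$ is a non-negative multiple of $-(\beta,\beta)\geq0$.

Put $C=\sum_d2^{-d}\dim R(\beta)_d<\infty$. The part of $R(\beta)^{\otimes n}$ of degree $\le0$ has dimension at most $C^n$. At least half of $\End_\cor(eT)$ lies in degrees $\le0$. Therefore $(\dim eT)^2\le2\,n!\,C^n$, and the length of $S^{\circ n}$ is at least $(n!/2C^n)^{1/2}$.
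\end{proof}

\subsection{R-matrices in families}
Let $\Lambda$ be a formal power series ring over $\cor$ in finitely many variables. A \emph{family} is a $\Lambda\otimes U'_q(\g)$-module which is a finite sum of weight spaces, each free of finite rank over $\Lambda$. Its special fiber is denoted by $\overline M$. Tensor products of families are taken over $\Lambda$.

Let $M,N$ be families whose special fibers are simple, one of them being real. Adjoin a variable $u-1$ to $\Lambda$. The homomorphisms $M\otimes N_u\to N_u\otimes M$ are the solutions of a linear system. Its corank is $1$ at the closed point by Lemma~\ref{lem:KKKO}. It is also $1$ at the generic point, by \S\ref{ss:R} applied over the algebraic closure of $\operatorname{Frac}\Lambda$. Hence the solutions form a free module of rank one which commutes with every base change. The composition of the generators in the two directions is a scalar, by \S\ref{ss:R}.

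Setting $u=1$, we get generators $\RR_{M,N}$ and $\RR_{N,M}$ over $\Lambda$, and an element
\[ D(M,N)=D(N,M)=\RR_{N,M}\RR_{M,N}\in\Lambda. \]
It is defined up to a unit. It is compatible with base change and is unchanged by a simultaneous spectral shift. This is a version, with several parameters, of the invariant $\de$ of \cite{KKKO18,KKOP20}.

\begin{lemma}\label{lem:D}
\begin{enumerate}[{\rm(i)}]
\item $D(\overline M_u,\overline N)\ne0$ in $\cor[[u-1]]$.
\item $D(M,N)$ is a unit if and only if $\overline M\otimes\overline N$ is simple.
\item Let $0\to X'\to M\otimes M'\to X\to0$ be an exact sequence of families. Then $D(X,N)$ and $D(X',N)$ divide $D(M,N)D(M',N)$, whenever these elements are defined.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (i) holds because the universal R-matrix is invertible, and (ii) follows from Lemma~\ref{lem:KKKO}. For (iii), replace $N$ by $N_u$. The composition of $\RR_{M',N_u}$ and $\RR_{M,N_u}$ is proportional to the universal R-matrix. By naturality it induces maps on $X\otimes N_u$ and $X'\otimes N_u$, and these are multiples of the generators. The same holds in the opposite direction. Compose the two and put $u=1$.
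\end{proof}

\subsection{Non-simply-laced finite types}
Let $A$ be of finite type with lacing number $r\in\{2,3\}$, and assume that $\ell\neq r$. There are vertices $1,2$ for which we may take $Q_{12}(x,y)=x^r-y$.

For $a$ in the maximal ideal of $\Lambda$, let $S(i)_a$ be the free $\Lambda$-module of rank one with the word $i$ and $x_1=a$. Let $S(12)_a$ and $S(21)_a$ be the modules of rank one with the indicated words, on which $\tau_1=0$ and the variables at the letters $1$ and $2$ act by $a$ and $a^r$. We omit the subscript when $\Lambda=\cor$. There are exact sequences
\begin{equation}\label{eq:ses}
\begin{aligned}
&0\to S(21)_a\to S(1)_a\circ S(2)_{a^r}\to S(12)_a\to0,\\
&0\to S(12)_a\to S(2)_{a^r}\circ S(1)_a\to S(21)_a\to0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:rank2}
\begin{enumerate}[{\rm(i)}]
\item The squares of $S(1)$, $S(2)$ and $S(12)$ are simple, and so are $S(2)\circ S(12)$ and $S(2)\circ S(21)$.
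\item $S(12)\circ S(21)$ is not simple.
\item Over $\cor((x))$, we have $S(1)_x\circ S(12)_x\simeq S(12)_x\circ S(1)_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first three modules are dual root modules for a suitable convex order, so (R3) applies. The module $S(2)\circ S(12)$ has the word $122$ twice and the word $212$ once. As in Case 1 of Proposition~\ref{prop:unit}, both copies of $122$ lie in the same composition factor. A second factor would be one-dimensional with the word $212$, and the braid relation on it would read $0=-1$. The case of $S(2)\circ S(21)$ is the same.

(ii) Since $r\geq2$, there is a one-dimensional module $S(121)$ on which all the $x_a$ and $\tau_a$ vanish. The composition
\[ S(12)\circ S(21)\to S(12)\circ S(1)\circ S(2)\to S(121)\circ S(2) \]
takes the generator to $\tau_3$ times the generator, so it is non-zero. Its source has dimension $6$ and its target has dimension $4$.

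(iii) The argument of (i) shows that $S(1)_x\circ S(12)_x$ is simple over $\cor((x))$, because the braid relation on the word $121$ would read $0=rx^{r-1}$. The composition
\[ S(1)_x\circ S(12)_x\to S(1)_x\circ S(2)_{x^r}\circ S(1)_x\to S(12)_x\circ S(1)_x \]
takes the generator to $\tau_2$ times the generator. It is thus a non-zero map between modules of the same dimension, and so it is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:nogo}
Suppose that $A$ is of finite type with lacing number $r>1$ and that $\ell\ne r$. Then no exact tensor functor $\Rmod\to\CC_\g$ takes all simple modules to simple modules.
\end{theorem}
\begin{proof}
Let $F$ be such a functor, and let $\mathfrak m$ be the maximal ideal of $\Lambda$. For a $\Lambda\otimes R$-module $M$ which is free of finite rank over $\Lambda$ and has its special fiber in $\Rmod$, put $F(M)=\varprojlim F(M/\mathfrak m^NM)$. Since $F$ is exact, this is a family. The construction is exact and commutes with tensor products and local base changes.

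\emph{Step} 1. Put $Y(x)=F(S(1)_x)$ and $Z(y)=F(S(2)_y)$. The element $\tau_1$ gives maps in both directions between $S(1)_x\circ S(2)_y$ and $S(2)_y\circ S(1)_x$. They are non-zero on the special fibers, and their composition is $x^r-y$. Since $F$ is faithful, their images under $F$ generate the spaces of homomorphisms. Thus $D(Y(x),Z(y))=y-x^r$. By the Weierstrass preparation theorem and Lemma~\ref{lem:D}~(i),
\[ D\bigl(Y(x)_u,Z(y)\bigr)=y-\phi(x,u),\qquad\phi(x,1)=x^r,\qquad\phi(0,u)\ne0, \]
for some $\phi\in\cor[[x,u-1]]$.

The cokernel of $\RR_{Y(x)_u,Z(y)}$ is killed by $y-\phi$ and has projective dimension one over $\cor[[x,y,u-1]]$. By the Auslander-Buchsbaum formula it is free over $\cor[[x,u-1]]$. So this R-matrix has constant rank along $y=\phi(x,u)$. Its image there is a family $X(x,u)$, which is a quotient of $Y(x)_u\otimes Z(\phi(x,u))$. By \eqref{eq:ses}, we have $X(x,1)=F(S(12)_x)$.

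\emph{Step} 2. Over $\cor[[x,x',u-1,w-1]]$, consider the families
\begin{align*}
Y&=Y(x)_u,&Z&=Z(\phi(x,u)),&X&=X(x,u),\\
Y'&=Y(x')_w,&Z'&=Z(x'^{\,r})_w,&X'&=F(S(21)_{x'})_w.
\end{align*}
Here $X$ is a quotient of $Y\otimes Z$, and $X'$ is a subfamily of $Y'\otimes Z'$ with free quotient. By Lemmas~\ref{lem:rank2}~(i) and \ref{lem:D}~(ii), the elements $D(Y,Y')$, $D(X,Z')$ and $D(Z,X')$ are units. Put $N=D(X,X')$. Lemma~\ref{lem:D}~(iii) gives
\begin{align}
N\mid D(X,Y')\mid D(Z,Y')&=\phi(x,u)-\phi(x',w),\label{eq:div1}\\
N\mid D(Y,X')\mid D(Y,Z')&=x'^{\,r}-\phi(x,u/w).\label{eq:div2}
\end{align}
Let $N_0$ be the restriction of $N$ to $u=w=1$. It divides $x'^{\,r}-x^r$, and it is not a unit by Lemma~\ref{lem:rank2}~(ii). It is not divisible by $x'-x$. Indeed, by Lemma~\ref{lem:rank2}~(iii), the R-matrices between $X$ and $Y'$ are invertible at the generic point of the line $x'=x$, $u=w=1$. So $D(X,Y')$ does not vanish on that line.

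\emph{Step} 3. Put $w=1$ in \eqref{eq:div2}. We see that the Weierstrass polynomial $x'^{\,r}-\phi(x,u)$ has a proper factor which is not a unit. Since $r\le3$, it has a root. Thus $\phi=g^r$ for some
\[g=g_0(u)+g_1(u)x+\cdots\in\cor[[x,u-1]].\]
We have $g_0\ne0$ because $\phi(0,u)\neq0$, and $g_1\neq0$ because $\phi(x,1)=x^r$. So the coefficient of $x$ in $\phi$ is $rg_0^{r-1}g_1\ne0$.

Now put $w=u$. By \eqref{eq:div2}, the restriction of $N$ is a non-unit dividing $x'^{\,r}-x^r$, and it is not divisible by $x'-x$. Hence it is divisible by $x'-\zeta x$ for some $r$-th root of unity $\zeta\ne1$. Then \eqref{eq:div1} gives $\phi(\zeta x,u)=\phi(x,u)$, so the coefficient of $x$ in $\phi$ is zero. This is a contradiction.
\end{proof}

Theorems \ref{thm:equiv}, \ref{thm:infinite} and \ref{thm:nogo} together prove the Main Theorem.

\begin{thebibliography}{KKOP24b}

\bibitem[AK97]{AK97} T.~Akasaka and M.~Kashiwara, \emph{Finite-dimensional representations of quantum affine algebras}, Publ. Res. Inst. Math. Sci. \textbf{33} (1997).

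\bibitem[FHR22]{FHR22} E.~Frenkel, D.~Hernandez and N.~Reshetikhin, \emph{Folded quantum integrable models and deformed W-algebras}, arXiv:2110.14600.

\bibitem[Fu20]{Fu20} R.~Fujita, \emph{Geometric realization of Dynkin quiver type quantum affine Schur-Weyl duality}, Int. Math. Res. Not. (2020).

\bibitem[Fu22]{Fu22} R.~Fujita, \emph{Affine highest weight categories and quantum affine Schur-Weyl duality of Dynkin quiver types}, Represent. Theory \textbf{26} (2022).

\bibitem[HL15]{HL15} D.~Hernandez and B.~Leclerc, \emph{Quantum Grothendieck rings and derived Hall algebras}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem[KKK15]{KKK15} S.-J.~Kang, M.~Kashiwara and M.~Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras II}, Duke Math. J. \textbf{164} (2015); arXiv:1308.0651.

\bibitem[KKK18]{KKK18} S.-J.~Kang, M.~Kashiwara and M.~Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. \textbf{211} (2018).

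\bibitem[KKKO15]{KKKO15} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).

\bibitem[KKKO16]{KKKO16} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras IV}, Selecta Math. \textbf{22} (2016).

\bibitem[KKKO18]{KKKO18} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Kas93]{Kas93} M.~Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. \textbf{69} (1993).

\bibitem[Kas02]{Kas02} M.~Kashiwara, \emph{On level-zero representations of quantized affine algebras}, Duke Math. J. \textbf{112} (2002).

\bibitem[KKOP20]{KKOP20} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Monoidal categorification and quantum affine algebras}, Compos. Math. \textbf{156} (2020).

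\bibitem[KKOP22]{KKOP22} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Simply-laced root systems arising from quantum affine algebras}, Compos. Math. \textbf{158} (2022); arXiv:2003.03265.

\bibitem[KKOP24]{KKOP24} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{PBW theory for quantum affine algebras}, J. Eur. Math. Soc. \textbf{26} (2024); arXiv:2011.14253.

\bibitem[KKOP24b]{KKOP24b} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Affinizations, R-matrices and reflection functors}, arXiv:2304.00238.

\bibitem[KO19]{KO19} M.~Kashiwara and S.-j.~Oh, \emph{Categorical relations between Langlands dual quantum affine algebras: doubly laced types}, J. Algebraic Combin. \textbf{49} (2019).

\bibitem[KO23]{KO23} M.~Kashiwara and S.-j.~Oh, \emph{$t$-quantized Cartan matrix and R-matrices for cuspidal modules over quiver Hecke algebras}, arXiv:2302.08700.

\bibitem[KP18]{KP18} M.~Kashiwara and E.~Park, \emph{Affinizations and R-matrices for quiver Hecke algebras}, J. Eur. Math. Soc. \textbf{20} (2018).

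\bibitem[KL]{KL} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I, II}, Represent. Theory \textbf{13} (2009); Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[KM17]{KM17} A.~Kleshchev and R.~Muth, \emph{Imaginary Schur-Weyl duality}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[LV11]{LV11} A.~Lauda and M.~Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. \textbf{228} (2011).

\bibitem[Lus93]{Lus93} G.~Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.

\bibitem[McN15]{McN15} P.~McNamara, \emph{Finite dimensional representations of Khovanov-Lauda-Rouquier algebras I: finite type}, J. Reine Angew. Math. \textbf{707} (2015).

\bibitem[Na21]{Na21} K.~Naoi, \emph{Equivalence between module categories over quiver Hecke algebras and Hernandez-Leclerc's categories in general types}, Adv. Math. \textbf{389} (2021).

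\bibitem[OS19]{OS19} S.-j.~Oh and T.~Scrimshaw, \emph{Categorical relations between Langlands dual quantum affine algebras: exceptional cases}, Comm. Math. Phys. \textbf{368} (2019), and its correction.

\bibitem[Qu25]{Qu25} S.~Qunell, \emph{Categorification of quantum boson algebras}, arXiv:2509.12163.

\bibitem[R08]{R08} R.~Rouquier, \emph{2-Kac-Moody algebras}, arXiv:0812.5023.

\bibitem[TW16]{TW16} P.~Tingley and B.~Webster, \emph{Mirkovi\'c-Vilonen polytopes and Khovanov-Lauda-Rouquier algebras}, Compos. Math. \textbf{152} (2016).

\bibitem[We16]{We16} B.~Webster, \emph{Unfurling Khovanov-Lauda-Rouquier algebras}, arXiv:1603.06311.

\end{thebibliography}

\end{document}
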